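\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\renewcommand{\d}{{\mathrm d}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\dist}{dist}

\title{{\bf The exact Li--Yau inequality on Carnot groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
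We prove that positive solutions of the heat equation on any Carnot group of step two satisfy the exact Li--Yau inequality $\Delta\log u\ge -N/(2t)$, and even its matrix version. The constant depends only on the rank, and polynomially. The proof studies Brownian motion conditioned on its endpoint and its L\'evy areas. It needs no curvature-dimension inequality and no assumption on abnormal geodesics. We also show that the inequality fails, for every $N$, on the Engel group and on all Carnot groups that project onto it. The restriction on the step therefore cannot be removed.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and Motivation}

Let $u$ be a positive solution of $\partial_tu=\Delta u$ on a complete $N$-dimensional Riemannian manifold with non-negative Ricci curvature. Li and Yau \cite{LY} proved that
\begin{equation}\label{LY}
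-\Delta\log u=|\nabla\log u|^2-\partial_t\log u\le\frac{N}{2t}.\tag{LY}
\end{equation}
Hamilton \cite{Ham} bounded the whole Hessian of $\log u$ from below when the sectional curvature is non-negative and the Ricci tensor is parallel. Inequality \eqref{LY} also holds on ${\rm RCD}(0,N)$ spaces \cite{Jiang}. The proofs of these results rest on Bochner's inequality.

For sub-Laplacians, Bochner's formula contains mixed horizontal and vertical derivatives of no definite sign. Cao--Yau \cite{CY}, Bakry--Baudoin--Bonnefont--Qian \cite{BBBQ} and Baudoin--Garofalo \cite{BG} absorb these terms at the price of a factor $\alpha>1$. On a Carnot group of step two, the results of \cite{BG} give
\begin{equation}\label{LYa}
|\nabla\log u|^2-\alpha\,\partial_t\log u\le\frac Ct,\qquad\alpha>1.\tag{LY$_\alpha$}
\end{equation}
We refer to \cite{Dir} for a recent study of Li--Yau inequalities on Dirichlet spaces.

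The case $\alpha=1$, which we call \emph{exact}, carries more information. Let $p_t$ be the heat kernel and $\d$ the distance to its pole. From \eqref{LYa} one gets a lower bound for $\Delta\log p_t$ of order $-1/t-\d^2/t^2$, whereas \eqref{LY} removes the second term. This is what is needed to let $t\to0$ in $\Delta(-4t\log p_t)$. The limit is the Laplacian comparison $\Delta\d^2\le2N$, which underlies the measure contraction property.

The measure contraction property was proved by Juillet \cite{Jui} on the Heisenberg groups and by Badreddine--Rifford \cite{BR} on all Carnot groups of step two. Borza--Rizzi \cite{BoR} showed that it fails on the Engel group. These results concern only the limit $t\to0$, and together with \eqref{LYa} they leave the following question:
\begin{center}
\emph{does the exact Li--Yau inequality hold on Carnot groups?}
\end{center}

\subsection{General Setting}

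We answer this question positively in step two and negatively in general. We first fix the setting and list the known facts that will be used.

\paragraph{A. Carnot groups:}
A Carnot group $\G$ of step $s$ is a connected and simply connected Lie group whose Lie algebra splits as $V_1\oplus\dots\oplus V_s$, with $[V_1,V_j]=V_{j+1}$, $V_s\ne0$ and $V_{s+1}=0$. Its rank is $r=\dim V_1$, and we assume $r\ge2$. Elements of $V_1$ are viewed as left-invariant vector fields. We fix an arbitrary scalar product on $V_1$. For an orthonormal basis $X_1,\dots,X_r$ we put
\[
\Delta=\sum_iX_i^2,\qquad|\nabla f|^2=\sum_i(X_if)^2.
\]
The Carnot--Carath\'eodory distance is denoted by $\d$, and $\d(g)=\d(e,g)$. The Engel group is the Carnot group whose layers have dimensions $2,1,1$.

\paragraph{B. Heat kernel:}
The fundamental solution $p_t$ of $\partial_t-\Delta$ with pole at $e$ is smooth and positive \cite{VSC}. In terms of the dilations $\delta_\lambda$ and of $Q=\sum_jj\dim V_j$, it satisfies
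\begin{equation}\label{scale}
p_{\lambda^2t}(\delta_\lambda g)=\lambda^{-Q}p_t(g).
\end{equation}
By \cite{Lea,Var},
\begin{equation}\label{varadhan}
\lim_{t\to0}-4t\log p_t(g)=\d^2(g),\qquad g\in\G.
\end{equation}

\paragraph{C. Positive solutions:}
A \emph{positive solution} is a smooth function $u>0$ on $\G\times(0,T)$ with $\partial_tu=\Delta u$. No growth condition is imposed. By the Widder-type representation theorem on Carnot groups \cite{BU}, every positive solution satisfies
\begin{equation}\label{widder}
u(g,t+\epsilon)=\int_\G p_t(h^{-1}g)\,u(h,\epsilon)\,\d h,\qquad t,\epsilon>0,\quad t+\epsilon<T.
\end{equation}

\subsection{Main Results}

The main theorem bounds each horizontal second derivative of $\log u$ separately, as Hamilton's inequality does.

\begin{theorem}\label{main}
There is an absolute constant $C_*$ with the following property. Let $\G$ be a Carnot group of rank $r$ and step at most two, and put $\Lambda=C_*r^6$. Then every positive solution $u$ on $\G$ satisfies
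\begin{equation}\label{matrix}
X^2\log u\ge-\frac{\Lambda}{2t}\,|X|^2\qquad\text{for all }X\in V_1.
\end{equation}
\end{theorem}

Taking the trace, integrating along curves, and letting $t\to0$, we obtain the following.

\begin{corollary}\label{cor}
In the setting of Theorem \ref{main}, put $N=r\Lambda$.
\begin{enumerate}
\item[(i)] Every positive solution satisfies \eqref{LY}.
\item[(ii)] Every positive solution satisfies, for $g,h\in\G$ and $0<t_1<t_2<T$,
\[
u(g,t_1)\le u(h,t_2)\Big(\frac{t_2}{t_1}\Big)^{N/2}\exp\Big(\frac{\d^2(g,h)}{4(t_2-t_1)}\Big).
\]
\item[(iii)] For $g\in\G$ and $X\in V_1$,
\[
\d^2(g\exp X)+\d^2(g\exp(-X))-2\d^2(g)\le2\Lambda|X|^2.
\]
\end{enumerate}
\end{corollary}

The Harnack inequality obtained from \eqref{LYa} has $\alpha\d^2$ in place of $\d^2$, so (ii) restores the Euclidean exponential factor. Horizontal semiconcavity of $\d^2$ was studied by Montanari--Morbidelli \cite{MM} and by Dragoni--Liu--Zhang \cite{DLZ}. The point of (iii) is that its constant is polynomial in the rank.

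The second theorem shows that step two is the limit.

\begin{theorem}\label{fail}
Let $\G$ be a Carnot group admitting a homomorphism onto the Engel group which maps first layer onto first layer. Then, for every scalar product on $V_1$,
\[
\inf_\G\Delta\log p_1=-\infty.
\]
In particular, \eqref{LY} holds on $\G$ for no finite $N$.
\end{theorem}

The hypothesis holds for all free Carnot groups of step at least three, and for all Carnot groups of rank two and step at least three. Hence \eqref{LY} holds on every Carnot group of rank $r$ and step $s$ if and only if $s\le2$. Theorem \ref{fail} is the parabolic counterpart of the result of \cite{BoR}, and we give a short direct proof of it.

We do not treat groups of higher step with no Engel quotient, and we do not claim that the power $r^6$ is optimal. Polynomial growth cannot be avoided, see Remark \ref{lower}.

\subsection{Strategy: conditioning on the endpoint}

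It is enough to study the heat kernel $q=p_{1/2}$ of the free group of step two. This is the density of the random point $\Gamma$ formed by the endpoint and the L\'evy areas of a Brownian path $B\colon[0,1]\to\R^r$. If all coordinates of $B$ but one are frozen, then $\Gamma$ is Gaussian. So $q$ is a mixture of Gaussians along every horizontal line, and
\[
X_i^2\log q=\text{(a conditional variance)}-\E[\kappa_i\mid\Gamma],\qquad
\kappa_i=\sup_{f}\frac{f(1)^2}{\int_0^1f^2}.
\]
Here $f$ runs over the non-zero linear combinations of $1$ and the frozen coordinates. The task is to bound $\E[\kappa_i\mid\Gamma]$ by a constant, however far $\Gamma$ is from the identity and however close it is to the abnormal set.

To do so, we write the path as a solution of a random linear equation
\[
B(s)=\int_0^s(a+MB)\,\d\tau+W(s).
\]
The vector $a$ is large when $\Gamma$ is large, but it does not enter the estimates. We show that the noise $W$, the matrix $M$ and the degeneracy of $B$ have conditional moments bounded uniformly in $\Gamma$. The bound on $M$ holds because each L\'evy area contains an independent two-sided exponential summand. It follows that $B$ is close to an exponential polynomial with controlled exponents. Such functions cannot concentrate at an endpoint, and this bounds $\kappa_i$.

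Several of the tools are classical. The probabilistic description of $q$ is due to Gaveau \cite{Gav}. The conditional Gaussian structure of the areas is used in coupling constructions \cite{BCK,ABBF}, and our integration by parts is of Bismut type \cite{Bis}. Writing a logarithmic second derivative of a mixture as a mean plus a variance is standard; see \cite[Lemma 2.6]{HZ} for a version for the heat kernel. We measure degeneracy by the distance from one coordinate to the span of the others, as in random matrix theory \cite{RV}. Endpoint inequalities for exponential sums are studied in \cite{Kos,Erd}.

\medskip

\noindent{\bf Organization.} Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{sec2}, and Theorem \ref{fail} in Section \ref{sec3}. Appendix \ref{app} proves the endpoint inequality in the form that we need.

\section{Li--Yau inequality in step two}\label{sec2}

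In this section $C$ denotes an absolute constant, which may change from line to line. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and the norm of $L^2(0,1)$, and $Ik(s)=\int_0^sk$.

\subsection{Brownian representation}

The free Carnot group $\F_r$ of step two consists of the pairs $(x,z)$, where $x\in\R^r$ and $z$ is a skew-symmetric $r\times r$ matrix. The product is
\[
(x,z)(x',z')=\Big(x+x',\ z_{ij}+z'_{ij}+\tfrac12(x_ix'_j-x_jx'_i)\Big).
\]
For $i\ne j$, let $Z_{ji}$ be the constant vector field with $Z_{ji}z_{ji}=1=-Z_{ji}z_{ij}$ which annihilates the other coordinates. The orthonormal frame is
\[
X_i=\partial_{x_i}+\frac12\sum_{j\ne i}x_jZ_{ji}.
\]
All these fields are divergence-free.

Let $B=(B^1,\dots,B^r)$ be a standard Brownian motion on $[0,1]$. The diffusion with generator $\frac12\Delta$ started at $e$ is, at time $1$, at the point
\[
\Gamma=(B(1),A),\qquad A_{ji}=\frac12\int_0^1\big(B^j\,\d B^i-B^i\,\d B^j\big).
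\]
So $\Gamma$ has density $q:=p_{1/2}$.

Almost surely the functions $1,B^1,\dots,B^r$ are linearly independent. For each $i$, define
\[
\cF_i=\sigma(B^j:j\ne i),\qquad\cV_i=\spn\{1,B^j:j\ne i\},\qquad\sigma_i=\dist_{L^2}(B^i,\cV_i).
\]
By the definition of $\sigma_j$,
\begin{equation}\label{coef}
|\lambda_j|\le\sigma_j^{-1}\,\|c+\lambda\cdot B\|\qquad\text{for all }c\in\R,\ \lambda\in\R^r.
\end{equation}

Put $\xi_i(k)=\int_0^1k\,\d B^i$. Given $\cF_i$, this is a white noise on $L^2(0,1)$, and $k$ is allowed to depend on $\cF_i$. The coordinates of $\Gamma$ which do not involve the index $i$ are $\cF_i$-measurable. By It\^o's product rule, the others are
\begin{equation}\label{linear}
B^i(1)=\xi_i(1),\qquad A_{ji}=\xi_i\big(B^j-\tfrac12B^j(1)\big),\quad j\ne i.
\end{equation}

We define three elements $k_i$, $k_{ij}$ ($j\neq i$) and $v_i$ of $\cV_i$ by requiring that, for all $f=c+\sum_{l\ne i}\lambda_lB^l\in\cV_i$,
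\begin{equation}\label{riesz}
\langle k_i,f\rangle=f(1),\qquad\langle k_{ij},f\rangle=\lambda_j,\qquad\langle v_i,f\rangle=\xi_i(f).
\end{equation}
The first two are $\cF_i$-measurable, and $\|k_{ij}\|\le\sigma_j^{-1}$ by \eqref{coef}. Write
\[
v_i=a_i+\sum_{j\ne i}M_{ij}B^j,\qquad M_{ii}=0,\qquad W^i=B^i-Iv_i.
\]
Then $M_{ij}=\langle k_{ij},v_i\rangle=\xi_i(k_{ij})$ for $j\ne i$, and
\begin{equation}\label{ode}
B(s)=\int_0^s\big(a+MB(\tau)\big)\,\d\tau+W(s),\qquad0\le s\le1.
\end{equation}

\subsection{Variance identity}

\begin{lemma}\label{ibp}
Let $(k,D)$ be either $(k_i,X_i)$ or $(k_{ij},Z_{ji})$, and assume that $\E\|k\|^2<\infty$. Then, almost surely,
\begin{equation}\label{ibp1}
\frac{Dq}{q}(\Gamma)=-\E[\xi_i(k)\mid\Gamma],\qquad
\frac{D^2q}{q}(\Gamma)=\E\big[\xi_i(k)^2-\|k\|^2\,\big|\,\Gamma\big].
\end{equation}
In particular,
\begin{equation}\label{variance}
(D^2\log q)(\Gamma)=\Var\big(\xi_i(k)\mid\Gamma\big)-\E\big[\|k\|^2\,\big|\,\Gamma\big].
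\end{equation}
\end{lemma}

\begin{proof}
Condition on $\cF_i$. By \eqref{linear}, the point $\Gamma$ and the variable $\xi_i(k)$ are jointly Gaussian. Their covariance is the vector
\[
\langle k,1\rangle\,\partial_{x_i}+\sum_{l\ne i}\big\langle k,B^l-\tfrac12B^l(1)\big\rangle Z_{li}.
\]
By \eqref{riesz}, it equals $\partial_{x_i}+\frac12\sum_{l\ne i}B^l(1)Z_{li}$ in the first case and $Z_{ji}$ in the second. In both cases it agrees with $D$ on the affine subspace carrying the conditional law of $\Gamma$. For $\varphi\in C_c^\infty(\F_r)$, Gaussian integration by parts therefore gives
\begin{align*}
\E[D\varphi(\Gamma)\mid\cF_i]&=\E[\varphi(\Gamma)\,\xi_i(k)\mid\cF_i],\\
\E[D^2\varphi(\Gamma)\mid\cF_i]&=\E\big[\varphi(\Gamma)\big(\xi_i(k)^2-\|k\|^2\big)\,\big|\,\cF_i\big].
\end{align*}
Since $\E\,\xi_i(k)^2=\E\|k\|^2<\infty$, we may take expectations. The left-hand sides become $-\int\varphi\,Dq$ and $\int\varphi\,D^2q$. This proves \eqref{ibp1}, and \eqref{variance} follows.
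\end{proof}

\subsection{Noise estimate}

The next lemma provides directions in path space that are unaffected by finitely many linear constraints.

\begin{lemma}\label{space}
Let $\cV\subset L^2(0,1)$ be a subspace of dimension at most $r$. There is a five-dimensional subspace $L\subset L^2(0,1)$ such that every $\phi\in L$ satisfies
\[
\int_0^1\phi=0,\qquad\phi\perp\cV,\qquad I\phi\perp\cV,\qquad\|I\phi\|\ge\frac{\|\phi\|}{15r}.
\]
\end{lemma}

\begin{proof}
The functions $\cos(\pi ls)$, $1\le l\le2r+5$, are orthogonal and have mean zero. Their primitives $\sin(\pi ls)/(\pi l)$ are orthogonal too. Since $\pi(2r+5)\le15r$, the first and the last property hold on their span. The other two impose at most $2r$ linear conditions.
\end{proof}

\begin{proposition}\label{noise}
For every $i$, almost surely,
\[
\E\big[\|W^i\|_\infty^4\,\big|\,\Gamma\big]\le10,\qquad\E\big[\sigma_i^{-4}\,\big|\,\Gamma\big]\le2(15r)^4.
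\]
\end{proposition}

\begin{proof}
Let $\cG_i$ be the $\sigma$-algebra generated by $\cF_i$ and $v_i$. By \eqref{linear} and \eqref{riesz}, $\Gamma$ is $\cG_i$-measurable. So it suffices to prove both bounds given $\cG_i$.

Let $\Pi$ be the orthogonal projection onto $\cV_i$. We have $Iv_i(s)=\langle v_i,\Pi{\bf 1}_{[0,s]}\rangle=\xi_i(\Pi{\bf 1}_{[0,s]})$, hence
\begin{equation}\label{W}
W^i(s)=\xi_i\big((1-\Pi){\bf 1}_{[0,s]}\big).
\end{equation}
Thus, given $\cF_i$, the processes $W^i$ and $v_i$ are independent centered Gaussians. In particular, $W^i$ has the same law given $\cG_i$ as given $\cF_i$.

\medskip
{\bf Step 1:} Since $B^i=W^i+Iv_i$, we have $W^i=\E[B^i\mid\cF_i,W^i]$. The inequalities of Jensen and Doob give
\[
\E\big[\|W^i\|_\infty^4\,\big|\,\cG_i\big]\le\E\|B^i\|_\infty^4\le3\,(4/3)^4<10.
\]

{\bf Step 2:} Condition on $\cG_i$, and apply Lemma \ref{space} to $\cV_i$. Let $Y$ be $15r$ times the orthogonal projection of $B^i$ onto $L$. As $L\perp\cV_i$, we have $15r\sigma_i\ge|Y|$.

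For $\phi\in L$ we have $\int_s^1\phi=-I\phi(s)$ and $I\phi\perp\cV_i$. So \eqref{W} gives $\langle\phi,W^i\rangle=-\xi_i(I\phi)$, which has variance $\|I\phi\|^2\ge\|\phi\|^2/(15r)^2$. The function $Iv_i$ is fixed by the conditioning. Hence $Y$ is a Gaussian vector in $L\cong\R^5$ whose covariance is at least the identity. Whatever its mean, its density is at most $(2\pi)^{-5/2}$, and
\[
\E\big[|Y|^{-4}\,\big|\,\cG_i\big]\le1+(2\pi)^{-5/2}\int_{|y|<1}|y|^{-4}\,\d y=1+(2\pi)^{-5/2}\,\frac{8\pi^2}{3}<2.\qedhere
\]
\end{proof}

\subsection{Drift estimate}

By Lemma \ref{ibp}, bounding $M$ amounts to bounding the vertical second derivatives of $q$ from above. We start with a finite-dimensional model.

\begin{lemma}\label{laplace}
Let $U,V$ be independent Gaussian vectors in $\R^2$, with identity covariance and arbitrary means. Then every non-negative $\psi\in C_c^\infty(\R)$ satisfies
\[
\E\,\psi''(U\cdot V)\le\E\,\psi(U\cdot V).
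\]
\end{lemma}

\begin{proof}
The vectors $P_\pm=(U\pm V)/\sqrt2$ are independent Gaussians with identity covariance, and $U\cdot V=\frac12|P_+|^2-\frac12|P_-|^2$. If $m_\pm=\E P_\pm$, then
\[
\E\,e^{-\theta|P_\pm|^2/2}=\frac1{1+\theta}\,\exp\Big(\frac{|m_\pm|^2}{2}\Big(\frac1{1+\theta}-1\Big)\Big),\qquad\theta\ge0.
\]
The first factor is the Laplace transform of a standard exponential variable. The second is that of a Poisson sum of such variables. Consequently $U\cdot V$ has the law of $S+R$, where $S$ has density $\frac12e^{-|s|}$ and $R$ is independent of $S$. This density is the fundamental solution of $1-\partial_s^2$. Hence
\[
\E(\psi-\psi'')(S+R)=\E\,\psi(R)\ge0.\qedhere
\]
\end{proof}

\begin{lemma}\label{vertical}
For $i\ne j$, we have $Z_{ji}^2q\le(15r)^2q$ on $\F_r$.
\end{lemma}

\begin{proof}
It suffices to show that, for non-negative $\varphi\in C_c^\infty(\F_r)$,
\begin{equation}\label{weakZ}
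\E\,Z_{ji}^2\varphi(\Gamma)\le(15r)^2\,\E\,\varphi(\Gamma).
\end{equation}
By Fubini's theorem we may fix the paths $B^l$, $l\ne i,j$, and take expectations in $B^i,B^j$ only. Put $\cV=\spn\{1,B^l:l\ne i,j\}$.

Let $Jk=Ik-\frac12\int_0^1k$. This operator has kernel $\frac12{\rm sgn}(s-s')$, so it is skew-adjoint and Hilbert--Schmidt. By \eqref{linear}, $A_{ji}$ is the double Wiener integral of this kernel against $\d B^j(s')\,\d B^i(s)$. For any orthonormal basis $(e_n)$ of $L^2(0,1)$ we thus have, with convergence in $L^2$,
\begin{equation}\label{chaos}
A_{ji}=\sum_{m,n}\langle Je_m,e_n\rangle\,\eta_m\zeta_n,\qquad\eta_m=\xi_j(e_m),\quad\zeta_n=\xi_i(e_n).
\end{equation}

Apply Lemma \ref{space} to $\cV$ and choose a unit vector $e_1\in L$. Then $Je_1=Ie_1$. Put
\[
\mu=\|Je_1\|\ge\frac1{15r},\qquad e_2=\mu^{-1}Je_1.
\]
Since $J$ is skew-adjoint, $e_1,e_2$ are orthonormal, and we complete them to an orthonormal basis. Both are orthogonal to $\cV$. By \eqref{linear}, applied to $i$ and to $j$, the only coordinate of $\Gamma$ which depends on $\eta_1,\eta_2,\zeta_1,\zeta_2$ is $A_{ji}=-A_{ij}$.

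Now fix also $\eta_n,\zeta_n$ for $n\ge3$. By \eqref{chaos}, $A_{ji}$ equals $\mu(\eta_1\zeta_2-\eta_2\zeta_1)$ plus an affine function of the four remaining variables. So
\[
A_{ji}=\mu\,U\cdot V+c,\qquad U=(\eta_1,\eta_2)+U_0,\quad V=(\zeta_2,-\zeta_1)+V_0,
\]
for some constants $c,U_0,V_0$. Let $\psi(s)$ be the value of $\varphi$ at $z_{ji}=\mu s+c$, the other coordinates being those of $\Gamma$. Then $\psi''=\mu^2Z_{ji}^2\varphi$. Lemma \ref{laplace} and $\mu^{-2}\le(15r)^2$ give \eqref{weakZ}.
\end{proof}

We write $|M|$ for the operator norm of $M$.

\begin{proposition}\label{drift}
Almost surely, $\E\big[|M|\,\big|\,\Gamma\big]\le Cr^2$.
\end{proposition}

\begin{proof}
Let $i\ne j$. By Proposition \ref{noise},
\[
\E\big[\|k_{ij}\|^2\,\big|\,\Gamma\big]\le\E\big[\sigma_j^{-2}\,\big|\,\Gamma\big]\le\sqrt2\,(15r)^2.
\]
So Lemma \ref{ibp} applies to $(k_{ij},Z_{ji})$. Since $M_{ij}=\xi_i(k_{ij})$, formula \eqref{ibp1} and Lemma \ref{vertical} give
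\[
\E\big[M_{ij}^2\,\big|\,\Gamma\big]=\frac{Z_{ji}^2q}{q}(\Gamma)+\E\big[\|k_{ij}\|^2\,\big|\,\Gamma\big]\le3(15r)^2.
\]
We conclude by $|M|^2\le\sum_{i,j}M_{ij}^2$.
\end{proof}

\subsection{Endpoint estimate}

The following lemma is deterministic. Note that its conclusion does not involve $a$.

\begin{lemma}\label{endpoint}
Let $B,W\colon[0,1]\to\R^r$ be continuous functions satisfying \eqref{ode} for some vector $a$ and some matrix $M$. Then every $f=c+\lambda\cdot B$ satisfies
\[
f(1)^2\le Cr^2\Big((1+|M|)\,\|f\|^2+|\lambda|^2\,\|W\|_\infty^2\Big).
\]
\end{lemma}

\begin{proof}
Put $\tau=(1+|M|)^{-1}$. Let $y\colon\R\to\R^r$ solve $y'=a+My$ with $y(1)=B(1)$. By \eqref{ode},
\[
(B-y)(s)=W(s)-W(1)-\int_s^1M(B-y).
\]
Since $\tau|M|\le1$, Gronwall's lemma gives
\begin{equation}\label{gronwall}
|B-y|\le6\|W\|_\infty\qquad\text{on }[1-\tau,1].
\end{equation}

Let $F(s)=c+\lambda\cdot y(1-\tau s)$. Then $F'(s)=-\tau\lambda\cdot e^{-s\tau M}y'(1)$. By the Cayley--Hamilton theorem, $F$ solves a linear equation with constant coefficients of order $r+1$. Its characteristic roots are $0$ and the eigenvalues of $-\tau M$, and they lie in the closed unit disc. By Lemma \ref{nik},
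\[
f(1)^2=F(0)^2\le Cr^2\int_0^1F^2=\frac{Cr^2}{\tau}\int_{1-\tau}^1(c+\lambda\cdot y)^2.
\]
By \eqref{gronwall}, the last integral is at most $2\|f\|^2+72\,\tau|\lambda|^2\|W\|_\infty^2$.
\end{proof}

\begin{proposition}\label{kernel}
There is an absolute constant $C_*$ such that $X_i^2\log q\ge-C_*r^6$ on $\F_r$, for every $i$.
\end{proposition}

\begin{proof}
By \eqref{riesz}, $\|k_i\|^2$ is the supremum of $f(1)^2$ over $f\in\cV_i$ with $\|f\|=1$. Lemma \ref{endpoint} and \eqref{coef} give
\[
\|k_i\|^2\le Cr^2\Big(1+|M|+\sum_{j,l=1}^r\sigma_j^{-2}\,\|W^l\|_\infty^2\Big).
\]
By Proposition \ref{noise} and the Cauchy--Schwarz inequality, each of the $r^2$ terms of the sum has conditional expectation at most $Cr^2$ given $\Gamma$. Together with Proposition \ref{drift}, this yields
\[
\E\big[\|k_i\|^2\,\big|\,\Gamma\big]\le C_*r^6\qquad\text{almost surely}.
\]
In particular $\E\|k_i\|^2<\infty$, so \eqref{variance} holds for $(k_i,X_i)$. Dropping the variance, we get $X_i^2\log q\ge-C_*r^6$ almost everywhere for the law of $\Gamma$. As $q$ is smooth and positive, the inequality holds everywhere.
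\end{proof}

\subsection{Passing to positive solutions}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $|X|=1$. Complete $X$ to an orthonormal basis of $V_1$, with $X$ as its first element. There is a surjective homomorphism $\F_r\to\G$ sending $X_1,\dots,X_r$ to this basis, and the pull-back of $u$ is a positive solution on $\F_r$. So we may assume that $\G=\F_r$ and $X=X_1$.

By Proposition \ref{kernel} and \eqref{scale}, we have $X^2\log p_t\ge-\Lambda/(2t)$. Equivalently, for every $g$ the function
\[
s\mapsto e^{\Lambda s^2/(4t)}\,p_t(g\exp(sX))
\]
is log-convex. By H\"older's inequality, an integral of log-convex functions is log-convex. So \eqref{widder} shows that the same holds with $u(\cdot,t+\epsilon)$ in place of $p_t$. This means that
\[
X^2\log u(\cdot,t+\epsilon)\ge-\frac{\Lambda}{2t}.
\]
Letting $\epsilon\to0$ gives \eqref{matrix}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
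Summing \eqref{matrix} over an orthonormal basis gives (i).

For (ii), let $\gamma\colon[t_1,t_2]\to\G$ be a shortest horizontal curve from $g$ to $h$, of constant speed. By (i), for almost every $t$,
\[
\frac{\d}{\d t}\log u(\gamma(t),t)\ge|\nabla\log u|^2-|\nabla\log u||\dot\gamma|-\frac N{2t}\ge-\frac{|\dot\gamma|^2}{4}-\frac N{2t}.
\]
It remains to integrate over $[t_1,t_2]$.

For (iii), apply \eqref{matrix} to the heat kernel of $\G$. The function $\ell_t=-4t\log p_t$ satisfies $X^2\ell_t\le2\Lambda|X|^2$. Hence
\[
\ell_t(g\exp X)+\ell_t(g\exp(-X))-2\ell_t(g)\le2\Lambda|X|^2,
\]
and we let $t\to0$ using \eqref{varadhan}.
\end{proof}

\begin{remark}\label{lower}
The function $p_t$ attains its maximum at $e$, and $p_t(e)=t^{-Q/2}p_1(e)$. So $\Delta\log p_t(e)=-Q/(2t)$, and \eqref{LY} forces $N\ge Q$. On $\F_r$ we have $Q=r^2$. The best constant valid for all groups of step two and rank $r$ therefore lies between $r^2$ and $C_*r^7$.
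\end{remark}

\section{Failure in higher step}\label{sec3}

In this section we prove Theorem \ref{fail}. We construct positive solutions with a large drift along the abnormal direction of the Engel group. In the limit they are governed by a harmonic oscillator, whose frequency can be chosen freely.

\paragraph{From the heat kernel to positive solutions.}
We first recall that \eqref{LY} can be written as a linear condition on $u$. A passage from the kernel to all solutions through a Harnack inequality is also used in \cite[\S4.7]{Dir}.

\begin{lemma}\label{transfer}
If $\Delta\log p_1\ge-N/2$ on a Carnot group $\G$, then every positive solution on $\G$ satisfies \eqref{LY}.
\end{lemma}

\begin{proof}
We have $\min_{V\in V_1}\big(V\log u+|V|^2/4\big)=-|\nabla\log u|^2$. So a positive solution satisfies \eqref{LY} if and only if
\[
t\mapsto t^{N/2}e^{|V|^2t/4}\,u(g\exp(tV),t)
\]
is non-decreasing for all $g\in\G$ and $V\in V_1$. By the hypothesis and \eqref{scale}, this holds for $p_t$. By \eqref{widder}, it then holds for $u(\cdot,\cdot+\epsilon)$, and we let $\epsilon\to0$.
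\end{proof}

\paragraph{Reduction to the Engel group.}
Let $\pi$ be the homomorphism from $\G$ onto the Engel group. Give the first layer of the Engel group the quotient scalar product. Choosing an orthonormal basis of $V_1$ adapted to $\ker\d\pi$, we see that
\begin{equation}\label{pull}
\Delta(f\circ\pi)=(\Delta f)\circ\pi
\end{equation}
for every smooth $f$.

In the Engel algebra, the elements of the first layer which commute with the second layer form a line. Let $Y$ be a unit vector on this line, and let $X$ be a unit vector of the first layer orthogonal to $Y$. Then $X$, $Y$, $[X,Y]$, $[X,[X,Y]]$ form a basis, and $[Y,[X,Y]]=0$. So, whatever the scalar product, there are global coordinates $(x,y,w,z)$ in which
\[
\Delta=X^2+Y^2,\qquad X=\partial_x,\qquad Y=\partial_y+x\,\partial_w+x^2\,\partial_z.
\]

\paragraph{Solutions with a large drift.}

\begin{proposition}\label{example}
For every $\lambda>0$ there are positive solutions $u_a$, $a\ge1$, on the Engel group, defined for all $t>0$, such that
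\[
\lim_{a\to\infty}\Delta\log u_a\big(0,\tfrac12\big)=-\lambda\tanh\lambda.
\]
\end{proposition}

\begin{proof}
Choose a smooth function $F>0$ on $\R$, bounded together with all its derivatives, with $F(\zeta)=e^{-\lambda^2\zeta/2}$ for $\zeta\ge0$. Let $b,\tilde b$ be independent real Brownian motions. For $1\le a\le\infty$, put
\[
U_a(x,\zeta,t)=\E\,F\Big(\zeta+\int_0^t(x+b_s)^2\,\d s+\frac1a\int_0^t(x+b_s)^2\,\d\tilde b_s\Big).
\]
The argument of $F$ is a quadratic polynomial in $x$ whose coefficients have moments of all orders. So we may differentiate in $(x,\zeta)$ under the expectation. By dominated convergence, $U_a$ and its $x$-derivatives converge pointwise to those of $U_\infty$ as $a\to\infty$. Kolmogorov's backward equation reads
\[
2\,\partial_tU_a=\partial_x^2U_a+2x^2\,\partial_\zeta U_a+\frac{x^4}{a^2}\,\partial_\zeta^2U_a.
\]

For finite $a$, define
\[
u_a(x,y,w,z,t)=e^{ay+a^2t}\,U_a(x,z/a,2t).
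\]
On functions of this form, $Y$ acts on the second factor as $a+a^{-1}x^2\partial_\zeta$. Hence $\partial_tu_a=\Delta u_a$, and $u_a$ is a positive solution. Moreover,
\[
Y^2\log u_a=a^{-2}x^4\,\partial_\zeta^2\log U_a,
\]
which vanishes at $x=0$. Therefore
\[
\Delta\log u_a\big(0,\tfrac12\big)=\partial_x^2\log U_a(0,0,1)\longrightarrow\partial_x^2\log U_\infty(0,0,1).
\]
For $a=\infty$ and $\zeta=0$, the argument of $F$ is non-negative. So the Cameron--Martin formula for the harmonic oscillator gives
\[
U_\infty(x,0,1)=\E\exp\Big(-\frac{\lambda^2}{2}\int_0^1(x+b_s)^2\,\d s\Big)=\frac{\exp\big(-\frac12x^2\lambda\tanh\lambda\big)}{\sqrt{\cosh\lambda}}.
\]
The second logarithmic derivative of this function is $-\lambda\tanh\lambda$.
\end{proof}

\paragraph{Proof of the theorem.}

\begin{proof}[Proof of Theorem \ref{fail}]
Suppose that $\Delta\log p_1\ge-N/2$ on $\G$ for some $N$. By \eqref{pull}, the functions $u_a\circ\pi$ are positive solutions on $\G$. Lemma \ref{transfer} and \eqref{pull} then give $\Delta\log u_a(0,\frac12)\ge-N$ for all $a$ and $\lambda$. By Proposition \ref{example}, $\lambda\tanh\lambda\le N$ for every $\lambda>0$. This is impossible.
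\end{proof}

\appendix

\section{Exponential polynomials: from the mean to the endpoint}\label{app}

Inequalities of the following type are known, see \cite{Kos,Erd}. For completeness we derive the one we need from the Tur\'an--Nazarov inequality \cite{Naz}. The latter states that there is an absolute constant $K\ge1$ such that
\begin{equation}\label{TN}
\sup_{\mathcal I}|F|\le e^{|\mathcal I|\max_l|{\rm Re}\,\nu_l|}\Big(\frac{K|\mathcal I|}{|E|}\Big)^{n-1}\sup_E|F|
\end{equation}
for every $F(s)=\sum_{l=1}^nc_le^{\nu_ls}$ with $c_l,\nu_l\in\mathbb C$, every bounded interval $\mathcal I$, and every $E\subset\mathcal I$ of positive measure.

\begin{lemma}\label{nik}
Let $\nu_1,\dots,\nu_n$ be complex numbers with $|\nu_l|\le1$, and let $F\colon\R\to\mathbb C$ solve $\prod_l(\partial_s-\nu_l)F=0$. Then
\[
|F(0)|^2\le16Kn^2\int_0^1|F|^2.
\]
\end{lemma}

\begin{proof}
A solution with given initial data depends continuously on the $\nu_l$, uniformly on $[0,1]$. So we may assume that the $\nu_l$ are distinct, and then \eqref{TN} applies to $F$. We may also assume that $\int_0^1|F|^2=1$.

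The set $E=\{s\in[0,1]:|F(s)|^2\le2\}$ has measure at least $\frac12$. For $s\ge1$, inequality \eqref{TN} on $[0,s]$ gives
\[
|F(s)|\le\sqrt2\,e^{s}(2Ks)^{n-1}\le\sqrt2\,e^{2Kns}.
\]
Put $\beta=2Kn+1$ and $G(s)=e^{-\beta s}F(s)$. Then
\[
\int_0^\infty|G|^2\le1+2\int_1^\infty e^{-2s}\,\d s\le2.
\]

The function $G$ belongs to the span $\mathcal E\subset L^2(0,\infty)$ of the functions $e^{(\nu_l-\beta)s}$. Differentiation maps $\mathcal E$ to itself, with trace $\sum_l(\nu_l-\beta)$. For an orthonormal basis $(g_l)$ of $\mathcal E$, we get
\[
\sum_l|g_l(0)|^2=-2\,{\rm Re}\sum_l\int_0^\infty g_l'\,\overline{g_l}=2\sum_l(\beta-{\rm Re}\,\nu_l)\le2n(\beta+1)\le8Kn^2.
\]
By the Cauchy--Schwarz inequality, $|F(0)|^2=|G(0)|^2\le8Kn^2\int_0^\infty|G|^2\le16Kn^2$.
\end{proof}

\end{document}
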